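# From Cherednik category O to stable bases via mirabolic Hodge modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the bigraded Frobenius character, with respect to a Hodge filtration, of every simple, standard and costandard module in category $\mathcal O$ of the rational Cherednik algebra of $S_n$, at every positive rational parameter. Standard modules give the K-theoretic stable basis of the Hilbert scheme of points in the plane, as conjectured by Bezrukavnikov–Okounkov and Gorsky–Neguț. Simple modules give the Leclerc–Thibon canonical basis. The proof rests on a vanishing theorem for the full dual Procesi bundle, which settles a conjecture of Ma.

## 1. Introduction

### 1.1. Bigraded characters of Cherednik modules

Haiman [Hai02] computed the bigraded Frobenius character of the diagonal coinvariants from the Procesi bundle $\mathcal P$ on the Hilbert scheme. Ma [Ma] extended this formula to the finite-dimensional simple module of the rational Cherednik algebra $H_c$ at $c=m/n$, for $m$ coprime to $n$. The second grading comes from the Hodge filtration of a cuspidal $D$-module, and the answer is the elliptic Hall algebra expression $Q_{m,n}\cdot1$. Boixeda Alvarez, Hameister and Ma [BHM26] have since treated the minimally supported simple modules at $c=m/n$ without the coprimality assumption. See also [BLM26] for related Hodge modules on $\mathrm{GL}_n$.

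Category $\mathcal O$ has a simple module $L_c(\lambda)$, a standard module $\Delta_c(\lambda)$ and a costandard module $\nabla_c(\lambda)$ for each $\lambda\vdash n$. We treat all of them. Twisting by the sign character exchanges $c$ and $-c$, so we take $c>0$.

### 1.2. Stable bases and the main theorem

For a generic slope $s$, let $\mathbf s^s_\lambda$ be the symmetric function attached to the Maulik–Okounkov stable basis of the Hilbert scheme (Section 3.3). Put $\ell=n-1$, and let $\kappa(\lambda)$ be the sum of the contents of $\lambda$.

Let $b$ be the denominator of $c$. Define $d_{\mu\lambda}(v)$ by
$$G^+(\lambda')=\sum_\mu d_{\mu\lambda}(v)\,|\mu'\rangle,$$
where $G^+$ is the canonical basis of the level one Fock space of $\widehat{\mathfrak{gl}}_b$ [LT96]. For $b=1$ put $d_{\mu\lambda}=\delta_{\mu\lambda}$. Let $(g_{\lambda\mu}(v))$ be the inverse matrix.

**Theorem 1** (= Theorems 6.2 and 7.5). *Let $c>0$ be rational. Each of $L_c(\lambda)$, $\Delta_c(\lambda)$ and $\nabla_c(\lambda)$ is the Hamiltonian reduction of a mixed Hodge module, from which it inherits a good filtration. For small $\varepsilon>0$,*
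$$\operatorname{ch}\operatorname{gr}\Delta_c(\lambda)=q^{c\kappa(\lambda)-\ell/2}\,\mathbf s^{c-\varepsilon}_\lambda,\qquad \operatorname{ch}\operatorname{gr}\nabla_c(\lambda)=q^{c\kappa(\lambda)-\ell/2}\,\mathbf s^{c+\varepsilon}_\lambda.\tag{1.1}$$
*There are integers $k_\lambda$ such that, with $v=(qt)^{1/2}$,*
$$\operatorname{ch}\operatorname{gr}L_c(\lambda)=\sum_{\mu\vdash n}v^{k_\mu-k_\lambda}\,g_{\lambda\mu}(v)\,q^{c\kappa(\mu)-\ell/2}\,\mathbf s^{c-\varepsilon}_\mu.\tag{1.2}$$

We do not give a closed formula for the $k_\lambda$. Corollary 7.6 computes all coefficients of (1.2), including these powers of $v$, by a finite recursion from the stable bases.

Formula (1.1) is the character statement in [GN17, Conjecture 6.5], whose K-theoretic form is attributed there to Bezrukavnikov and Okounkov. We do not address the remaining functorial parts of that conjecture. For $c=m/n$ in lowest terms and $\lambda=(n)$, formula (1.2) expands the character computed in [Ma].

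### 1.3. Vanishing of higher cohomology

A twisted equivariant Hodge module $M$ on the enhanced nilpotent cone gives a module $\mathbb H(M)$ in category $\mathcal O$ and a coherent sheaf $\mathcal F(M)$ on the Hilbert scheme $Y$.

**Theorem 2** (= Theorem 5.4). *For every rational $c\ge0$ and every such $M$,*
$$H^{i}(Y,\mathcal F(M)\otimes\mathcal P^\vee)=0\quad(i>0),\qquad H^0(Y,\mathcal F(M)\otimes\mathcal P^\vee)\cong\operatorname{gr}\mathbb H(M).$$

For the cuspidal module this proves [Ma, Conjecture 1.1]. In [Ma] and [BHM26] the vanishing was obtained for the hook summands of $\mathcal P^\vee$, and the full statement was left as a conjecture.

### 1.4. Applications

Stable envelopes of positive slope are classes of coherent sheaves, and every $\mathbf s^s_\lambda$ with $s>0$ is Schur positive (Corollary 5.5).

We also find that the stable basis changes across a wall by a diagonal conjugate of the Leclerc–Thibon involution (Corollary 7.6). Gorsky and Neguț [GN17] conjectured this, with an explicit diagonal matrix. Kononov and Smirnov [KS23] derived it from 3d mirror symmetry, which we do not use.

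### 1.5. Method and related work

We show that the derived fibers of $\mathcal F(M)$ at the torus fixed points have weights in a window of slope $c$. Every sheaf in this window is built from stable envelopes of slightly smaller slope, with cohomological shifts in one direction only. Hodge theory shows that these envelopes are themselves sheaves. Vanishing then propagates from slope $0$, one wall at a time.

Several ideas come from elsewhere. Wall-crossing for Hodge filtrations, and its use to prove vanishing, follows Davis and Vilonen [DV]. The weight bound is a derived version of the comparison of motivic Chern classes with stable envelopes in [FRW21, KW22]. Windows come from [Tel00, HL15], and the idea of categorifying stable envelopes with them is due to Halpern-Leistner, Maulik and Okounkov. The slope $0$ case is close to [BF14]. Hodge structures on projective objects are constructed as in [BGS96, §4.5].

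## 2. Cherednik algebras and mirabolic Hodge modules

### 2.1. Category $\mathcal O$

Fix $n\ge2$, and let $\mathfrak h$ be the reflection representation of $S_n$. The algebra $H_c$ is generated by $S_n$, commuting elements $x\in\mathfrak h^*$ and commuting elements $y\in\mathfrak h$, with
$$[y,x]=x(y)-c\sum_{\sigma}\langle\alpha_\sigma,y\rangle\langle\alpha_\sigma^\vee,x\rangle\,\sigma,$$
where $\sigma$ runs over the transpositions. Let $\mathrm h=\frac12\sum(x_iy_i+y_ix_i)$. Let $\mathrm e$ and $\mathrm e_-$ be the trivial and sign idempotents. For $c\ge0$, the algebras $H_c$ and $\mathrm eH_c\mathrm e$ are Morita equivalent [BE09].

Let $\mathcal O_c$ consist of the finitely generated modules on which the $x$'s act locally nilpotently. The automorphism $x\mapsto y$, $y\mapsto -x$ turns it into the category of [GGOR03]. The module $\Delta_c(\lambda)=\mathbb C[y]\otimes V_\lambda$ has highest $\mathrm h$-weight $c\kappa(\lambda)-\ell/2$. Here $\kappa(\lambda)=n(\lambda')-n(\lambda)$ and $n(\lambda)=\sum(i-1)\lambda_i$.

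The modules $\Delta_c(\lambda)$ and $\nabla_c(\lambda)$ contain $L_c(\lambda)$ once. Their other composition factors $L_c(\mu)$ satisfy $c(\kappa(\lambda)-\kappa(\mu))\in\mathbb Z_{>0}$. The class of a module in the Grothendieck group is determined by its character for $S_n$ and $\mathrm h$.

Filter $H_c$ by order in $y$, and put $\hbar=qt$. For a module with an $\mathrm h$-stable good filtration, give the $k$-eigenspace of $\mathrm h$ in $\operatorname{gr}_p$ the weight $q^k\hbar^p$. Then $x$ and $y$ have weights $q$ and $t$. We write $\operatorname{ch}$ for the resulting Frobenius character.

The **degree** of $q^it^j$ is $i-j$. We allow rational powers of $q$, as formal twists. A subscript $m$ on a graded space denotes its part of degree $m$, which is still graded by powers of $\hbar$.

### 2.2. The Hilbert scheme

Let $Y$ be the Hilbert scheme of $n$ points in $\mathbb C^2$ with center of mass $0$, acted on by $A=(\mathbb C^*)^2$. Its fixed points are the monomial ideals $I_\lambda$, with the rows of $\lambda$ along $x$. The cotangent weights at $I_\lambda$ are $q^{a+1}t^{-l}$ and $q^{-a}t^{l+1}$, for the arms and legs $(a,l)$ of the boxes, with one $q$ and one $t$ removed. The fiber of $\mathcal O(1)$ at $I_\lambda$ has degree $\kappa(\lambda)$.

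By [Hai01, Hai02, BKR01], the Procesi bundle has no higher self-extensions, and
$$\Phi=R\operatorname{Hom}(\mathcal P,-)$$
is an equivalence onto the derived category of bigraded $\mathbb C[x,y]\rtimes S_n$-modules. The fiber of $\mathcal P$ at $I_\mu$ has character $\widetilde H_\mu$. Also $\mathcal P\mathrm e=\mathcal O$ and $\mathcal P\mathrm e_-=\mathcal O(1)$. Call a sheaf $E$ **acyclic** if $\Phi(E)$ is concentrated in cohomological degree $0$.

### 2.3. Hamiltonian reduction

Let $V=\mathbb C^n$, $G=\mathrm{GL}(V)$, $\mathfrak g=\mathfrak{sl}_n$ and $X=\mathfrak g\times V$. Let $\mathscr D$ be the algebra of differential operators on $X$. Let $\tau:\mathfrak{gl}_n\to\mathscr D$ be the differential of the action on functions, and put $\tau^c=\tau+c\operatorname{tr}$.

By [GG06, GGS09], in the conventions of [Ma, §2], there is a filtered isomorphism
$$\bigl(\mathscr D/\mathscr D\tau^c(\mathfrak{gl}_n)\bigr)^G\cong \mathrm eH_c\mathrm e.\tag{2.1}$$
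It also holds with $c$ an indeterminate [Los12]. It sends $H_{\mathfrak g}:=\mathrm{Eu}_{\mathfrak g}+\frac{n^2-1}2$ to $\mathrm e\mathrm h$, where $\mathrm{Eu}_{\mathfrak g}$ is the Euler field. Indeed, each of these elements is the normalized commutator of the quadratic invariant with the Laplacian.

Let $\mathcal N\subset\mathfrak g$ be the nilpotent cone. Let $\mathcal C_c$ be the category of coherent $\mathscr D$-modules supported on $\mathcal N\times V$ on which $\tau^c$ integrates to an action of $G$. For $c\ge0$, define
$$\mathbb H:\mathcal C_c\to\mathcal O_c,\qquad \mathbb H(M)=H_c\mathrm e\otimes_{\mathrm eH_c\mathrm e}M^G.$$
This functor is exact. Its left adjoint $N\mapsto(\mathscr D/\mathscr D\tau^c(\mathfrak{gl}_n))\otimes \mathrm eN$ is a right inverse, and takes values in $\mathcal C_c$ because $\mathbb C[\mathfrak g]^G_+$ acts locally nilpotently on the result. So $\mathbb H$ is a Serre quotient functor. In particular, $L_c(\lambda)=\mathbb H(M_c(\lambda))$ for a unique simple object $M_c(\lambda)$.

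The group $G$ has finitely many orbits on $\mathcal N\times V$, with connected stabilizers [AH08]. Each orbit is therefore stable under scaling of $\mathfrak g$. The objects of $\mathcal C_c$ are regular holonomic. For rational $c$, the simple ones have the form $\mathrm{IC}(O,\mathcal K)$, where $O$ is an orbit and $\mathcal K$ is a rank one connection with finite monodromy. On them $H_{\mathfrak g}$ acts semisimply, with eigenvalues in one coset of $\mathbb Z$ in $\mathbb Q$.

### 2.4. Hodge modules

We use complex mixed Hodge modules [Sai88, Sai90, SS]. The following facts are standard.

- **(H1)** Morphisms are strict, so $\operatorname{gr}=\operatorname{gr}^F$ is exact.
- **(H2)** Let $\pi$ be projective. Then the filtered direct image $\pi_+M$ is strict, and $\operatorname{gr}\pi_+M$ depends only on $\operatorname{gr}M$, equivariantly [Lau83]. Moreover $\operatorname{gr}\mathrm{DR}\,\pi_+M=R\pi_*\operatorname{gr}\mathrm{DR}\,M$.
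- **(H3)** Let $j$ be the inclusion of the complement of a simple normal crossing divisor $D$ in a smooth variety $Z$. Let $\mathcal K$ be a rank one connection with finite monodromy, and $\mathcal E$ its extension with residues in $[0,1)$. Then $\operatorname{gr}\mathrm{DR}\,j_*\mathcal K\simeq\bigoplus_k\Omega^k_Z(\log D)\otimes\mathcal E[\dim Z-k]$.

  On the line, the module $\mathscr D/\mathscr D(z\partial_z+1-\beta)$ with its order filtration is the Hodge module $j_*z^\beta$ for $0\le\beta<1$, and $j_!\mathcal O$ for $\beta=1$ [Sai90, §3].
- **(H4)** The spaces $\operatorname{Ext}^k_{\mathscr D}(M,M')$ carry mixed Hodge structures, compatibly with composition and evaluation. Every morphism of Hodge structures $\mathbb C\to\operatorname{Ext}^1_{\mathscr D}(M,M')$ comes from an extension of Hodge modules.

Let $\mathrm{MHM}_c$ be the category of mixed Hodge modules $M$ such that the underlying module lies in $\mathcal C_c$, the operator $H_{\mathfrak g}$ is semisimple with rational eigenvalues, and $F$ is stable under $G$ and $H_{\mathfrak g}$. It is closed under subquotients. Its simple objects are the $\mathrm{IC}(O,\mathcal K)$, tensored with one-dimensional Hodge structures. We bigrade $\operatorname{gr}M$ as in Section 2.1, using $H_{\mathfrak g}$ in place of $\mathrm h$.

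Write points of $T^*X$ as $(x,y,\mathsf v,\mathsf w)$. The sheaf $\operatorname{gr}M$ lives on the zero fiber of the moment map. On the open set where $\mathbb C\langle x,y\rangle\mathsf v=V$, the moment map is smooth and its zero fiber is a $G$-torsor over $Y$. Restriction and descent give an exact functor $\mathcal F$ from $\mathrm{MHM}_c$ to $A$-equivariant coherent sheaves on $Y$.

### 2.5. The quantized Procesi bundle

Microlocal reduction along $\tau^c$ gives an $A$-equivariant quantization $\mathscr A$ of $Y$ over $\mathbb C[[\hbar]]$. The Rees module of $M\in\mathrm{MHM}_c$ descends to an $\hbar$-flat $\mathscr A$-module $\mathscr M$ with $\mathscr M/\hbar=\mathcal F(M)$. The bundle $\mathcal P$ deforms to a locally free $\mathscr A$-module $\mathscr P$ with $\mathscr P\mathrm e=\mathscr A$.

By [KR08, Los12, Los14], the $A$-finite part of $\operatorname{End}(\mathscr P)^{\rm op}$ is the Rees algebra of $H_{c'}$, compatibly with (2.1), where $c'\in\{c,-1-c\}$.

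In our conventions $c'=c$. Indeed, $\mathscr P\mathrm e_-$ quantizes $\mathcal O(1)$, so it is the descent of $\mathscr D/\mathscr D\tau^{c-1}(\mathfrak{gl}_n)$. Its endomorphisms therefore give the spherical algebra with parameter $c-1$. They also give $\mathrm e_-H_{c'}\mathrm e_-\cong \mathrm eH_{c'-1}\mathrm e$. Hence $c'-1\in\{c-1,-c\}$, and the two conditions together force $c'=c$.

## 3. Window categories on the Hilbert scheme

### 3.1. Attracting cells

The following is standard; see [Tel00, §2].

**Lemma 3.1.** *Let $\mathbb G_m$ act on a smooth quasi-projective variety $Z$, and let $E$ be an equivariant perfect complex. Split the conormal bundle of a fixed component $F$ as $N^+\oplus N^-$ by the sign of the weights. Let $C_F$ be the Białynicki-Birula cell with conormal bundle $N^+$ along $F$. Then $R\Gamma_{C_F}(E)$ has a filtration, finite in each weight, with associated graded*
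$$R\Gamma\bigl(F,\;E|_F\otimes\det(N^+)^*\otimes\operatorname{Sym}((N^+)^*\oplus N^-)\bigr)[-\operatorname{rk}N^+].$$
*If the union $Z^+$ of the cells is closed, then $R\Gamma_{Z^+}(E)$ has a finite filtration with subquotients $R\Gamma_{C_F}(E)$.*

Apply this to the one-parameter subgroup of $A$ that measures degree. The union of the cells is the closed set $\mathcal L$ of subschemes supported on the line $x=0$.

The cell $\mathcal L_\lambda$ through $I_\lambda$ has conormal space $N_\lambda$, spanned by the weights $q^{a+1}t^{-l}$. So $\det N_\lambda$ has degree $n(\lambda)+n(\lambda')+\ell$. Since $\mathcal O(1)$ is ample, the boundary of $\mathcal L_\lambda$ meets only cells $\mathcal L_\mu$ with $\kappa(\mu)<\kappa(\lambda)$. Put $\Lambda(N_\lambda)=\sum(-1)^k[\wedge^kN_\lambda]$.

### 3.2. Windows

Write $E|_\lambda$ for the derived fiber at $I_\lambda$. For $s\in\mathbb Q$, put
$$m^-_\lambda=s\kappa(\lambda)-n(\lambda)-\tfrac\ell2,\qquad m^+_\lambda=s\kappa(\lambda)+n(\lambda')+\tfrac\ell2.$$
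Thus $m_\lambda^+-m_\lambda^-=\deg\det N_\lambda$.

**Definition 3.2.** The window $\mathcal W_s$ consists of the bounded complexes $E$ of $A$-equivariant coherent sheaves, supported on $\mathcal L$, such that each $E|_\lambda$ has degrees in $[m^-_\lambda,m^+_\lambda]$. For such $E$, put
$$\operatorname{bot}_\lambda E=(E|_\lambda)_{m_\lambda^-},\qquad\operatorname{top}_\lambda E=(E|_\lambda)_{m^+_\lambda}\otimes\det N_\lambda^*[-\ell].$$
Call $\lambda$ **leading** for $E$ if $I_\lambda\in\operatorname{Supp}E$ and $\kappa(\lambda)$ is maximal with this property.

Every nonzero $E$ has a leading partition.

**Lemma 3.3.** *Let $E,E'\in\mathcal W_s$.*

1. *$R\operatorname{Hom}(E,E')_0$ has a finite filtration with subquotients $\operatorname{Hom}(\operatorname{bot}_\lambda E,\operatorname{top}_\lambda E')$.*
2. *If $E$ is a sheaf, then $\operatorname{bot}_\lambda E\in D^{\le0}$ and $\operatorname{top}_\lambda E\in D^{\ge0}$.*
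3. *If $\lambda$ is leading for $E$, then $\operatorname{bot}_\lambda E\cong\operatorname{top}_\lambda E\ne0$ and $[E|_\lambda]=[\operatorname{bot}_\lambda E]\,\Lambda(N_\lambda)$.*

*Proof.* (1) Apply Lemma 3.1 to $E^\vee\otimes E'$, which is supported on $\mathcal L$. Its fiber at $I_\lambda$ has degrees at most $\deg\det N_\lambda$. So only $\operatorname{Sym}^0$ contributes to degree $0$, and it gives the stated term.

(2) The derived fiber of a sheaf lies in $D^{\le0}$. Lemma 3.1 identifies $\operatorname{top}_\lambda E$ with $R\Gamma_{\mathcal L_\lambda}(E)_{m^-_\lambda}$, which lies in $D^{\ge0}$.

(3) Near $I_\lambda$, the support of $E$ lies in $\mathcal L_\lambda$. Let $Q$ be the derived restriction of $E$ to the opposite cell $\operatorname{Spec}\operatorname{Sym}N_\lambda$. Its support is invariant and has the origin as an isolated point, so it is the origin. Thus $Q$ has nonzero, finite-dimensional cohomology.

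The fiber $E|_\lambda$ is the Koszul complex $Q\otimes\wedge^\bullet N_\lambda$. Its part of lowest degree is that of $Q$. Its part of highest degree is that of $Q$, tensored with $\det N_\lambda[\ell]$. The window has length $\deg\det N_\lambda$, so $Q$ is concentrated in degree $m_\lambda^-$. Hence $Q\cong\operatorname{bot}_\lambda E\cong\operatorname{top}_\lambda E$. ∎

**Lemma 3.4.** *Suppose that $T_\lambda\in\mathcal W_s$ is given for every $\lambda$. Assume that $\operatorname{bot}_\mu T_\lambda=0$ for $\mu\neq\lambda$, and that $\operatorname{bot}_\lambda T_\lambda$ is a line in cohomological degree $0$. Then every $E\in\mathcal W_s$ is an iterated extension of the objects*
$$\operatorname{Hom}(\operatorname{bot}_\lambda T_\lambda,\operatorname{bot}_\lambda E)\otimes T_\lambda.$$
*In particular, the $T_\lambda$ are unique up to powers of $\hbar$. If every $\Phi(T_\lambda)$ lies in $D^{\le0}$, then every sheaf in $\mathcal W_s$ is acyclic.*

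*Proof.* By Lemma 3.3, $\lambda$ is the only leading partition of $T_\lambda$, and
$$R\operatorname{Hom}(T_\lambda,E)_0\cong\operatorname{Hom}(\operatorname{bot}_\lambda T_\lambda,\operatorname{top}_\lambda E).$$
In particular $R\operatorname{Hom}(T_\lambda,T_\lambda)_0=\mathbb C$.

Let $\lambda$ be leading for $E$, so that $\operatorname{top}_\lambda E\cong\operatorname{bot}_\lambda E$. Let $E'\in\mathcal W_s$ be the cone of the evaluation map $R\operatorname{Hom}(T_\lambda,E)_0\otimes T_\lambda\to E$. Then $\operatorname{top}_\lambda E'=0$, so $I_\lambda\notin\operatorname{Supp}E'$ by Lemma 3.3(3).

Any new fixed point in the support has smaller $\kappa$, and $\operatorname{bot}_\mu E'\cong\operatorname{bot}_\mu E$ for $\mu\ne\lambda$. Induction proves the first claim.

If $E$ is a sheaf, all the coefficients lie in $D^{\le0}$ by Lemma 3.3(2). Hence $\Phi(E)\in D^{\le0}$. ∎

### 3.3. Stable bases

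Call $s$ a **wall** if $s(\kappa(\lambda)-\kappa(\mu))\in\mathbb Z$ for some $\lambda,\mu$ with $\kappa(\lambda)\neq\kappa(\mu)$. The walls form a discrete set containing $0$. The open intervals between them are the **alcoves**.

For $s$ in an alcove, the stable envelope $\mathrm{Stab}^s_\lambda$ [Oko17, GN17] is the unique class in the $A$-equivariant K-theory of $Y$ with the following properties.

- It is supported on $\mathcal L_\lambda$ and on cells with smaller $\kappa$.
- Its restriction to $I_\lambda$ is $t^{n(\lambda)}\Lambda(N_\lambda)$.
- Its restriction to each $I_\mu$ has degrees in
$$s(\kappa(\mu)-\kappa(\lambda))+[-n(\mu),\,n(\mu')+\ell].\tag{3.1}$$

Uniqueness holds because, for $\kappa(\mu)<\kappa(\lambda)$, the endpoints of (3.1) are not integers, so no nonzero multiple of $\Lambda(N_\mu)$ fits in the interval. We put
$$\mathbf s^s_\lambda=\operatorname{ch}\Phi(\mathrm{Stab}^s_\lambda)=\sum_\mu\frac{\mathrm{Stab}^s_\lambda|_\mu\cdot\widetilde H_\mu(q^{-1},t^{-1})}{\Lambda(T^*_{I_\mu}Y)}.$$
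Using $\mathcal P$ in place of $\mathcal P^\vee$ would shift the slope by $1$, tensor with the sign representation and multiply by a monomial.

## 4. Weights of Hodge associated graded sheaves

### 4.1. Weight bound

Let $\widetilde G=G\times\mathbb G_m$, where the second factor scales $\mathfrak g$ so that linear functions have weight $1$. For a cocharacter $\gamma$ of $\widetilde G$, let $\theta$ be the vector field that acts on functions by their $\gamma$-weight. For $M\in\mathrm{MHM}_c$, the eigenvalues of $\theta$ grade $\operatorname{gr}M$.

Choose homogeneous linear coordinates on $X$. Let $w_+$ be the sum of their positive weights, and $-w_-$ the sum of their negative weights.

**Proposition 4.1.** *At every $\gamma$-fixed point of $T^*X$, the derived fiber of $\operatorname{gr}M$ has $\theta$-weights in $[-w_+,w_-]$.*

*Proof.* **Step 1.** Let $\pi:Z\to X$ be a projective $\widetilde G$-map with $Z$ smooth, and let $D\subset Z$ be an invariant simple normal crossing divisor. Let $\mathcal K$ be a twisted equivariant rank one connection on $Z\setminus D$ with finite monodromy. We prove the bound for the complex $C=\pi_+j_*\mathcal K$.

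Put $E=\operatorname{gr}\mathrm{DR}\,C$. By (H2) and (H3), $E$ is a sum of shifts of the complexes $R\pi_*(\Omega^k_Z(\log D)\otimes\mathcal E)$.

At a fixed point of $Z$, take homogeneous local coordinates $z_i$ of weights $a_i$, with $D=\{z_1\cdots z_r=0\}$. The fiber of $\mathcal E$ has weight $\sum_{i\le r}\beta_ia_i$, where $\beta_i\in[0,1)$ are the residues. The forms $dz_i/z_i$ have weight $0$. So the weights of the fiber of $\Omega_Z^k(\log D)\otimes\mathcal E$ are at most
$$\sum_{i\le r}\beta_ia_i+\sum_{i>r,\ a_i>0}a_i\ \le\ \sum_{a_i>0}a_i.$$
The last sum is the weight of $\det N^+$.

Let $X^+\subset X$ be the zero set of the coordinates of positive weight. Since $\pi$ is proper, $\pi^{-1}(X^+)=Z^+$. By Lemma 3.1, $R\Gamma_{X^+}(E)$ has weights at most $0$.

The derived restrictions of $E$ and of $R\Gamma_{X^+}(E)$ to $X^\gamma$ agree. The Koszul complex that computes them raises weights by at most $w_+$. Applying the same argument to $\gamma^{-1}$, we find that $E|_{X^\gamma}$ has weights in $[-w_-,w_+]$.

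Now $E\otimes\omega_X^{-1}$ is the derived restriction of $\operatorname{gr}C$ to the zero section, and $\omega_X$ has weight $w_+-w_-$. So $(\operatorname{gr}C)|_{X^\gamma}$ has weights in $[-w_+,w_-]$.

Each weight component of $(\operatorname{gr}C)|_{T^*X^\gamma}$ has closed conic support. It therefore vanishes if its restriction to the zero section does. This proves the bound for $C$.

**Step 2.** The bound is preserved by shifts and cones. By (H1) we may assume that $M=\mathrm{IC}(O,\mathcal K)$, and we use induction on $\dim O$.

Take an equivariant resolution $Z\to\overline O$ in which $O$ is the complement of a simple normal crossing divisor. Then $M\subset H^0C$. The modules $H^0C/M$ and $H^kC$, for $k\neq0$, lie in $\mathrm{MHM}_c$ and have smaller support. By (H2), the cohomology sheaves of $\operatorname{gr}C$ are the $\operatorname{gr}H^kC$. The bound for $M$ follows from Step 1 and the inductive hypothesis. ∎

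### 4.2. Descent to the Hilbert scheme

**Corollary 4.2.** *For $M\in\mathrm{MHM}_c$, the sheaf $\mathcal F(M)$ lies in $\mathcal W_c$.*

*Proof.* Its support lies in $\mathcal L$ because $x$ is nilpotent on the support of $M$.

Represent $I_\lambda$ by $p\in T^*X$, with $V=\mathbb C[x,y]/I_\lambda$. Let $\rho(z)$ act on $x^iy^j\in V$ by $z^{i-j}$. Then $\gamma=(\rho,\mathrm{id})$ fixes $p$, and
$$\operatorname{tr}d\rho=\kappa(\lambda),\qquad w_+-w_-=n^2-1-\kappa(\lambda).$$
The degree on the fiber of $\mathcal F(M)$ equals the $\theta$-weight plus $c\kappa(\lambda)+\frac{n^2-1}2$. After this shift, the interval $[-w_+,w_-]$ has midpoint $(c+\frac12)\kappa(\lambda)$. This is the midpoint of $[m^-_\lambda,m^+_\lambda]$.

Let $w_0$ be the sum of the positive weights of $\rho$ on $\mathfrak{gl}_n$. As a graded space, $T_p(T^*X)$ is the sum of $T_{I_\lambda}Y$ and two copies of $\mathfrak{gl}_n$. Hence
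$$w_++w_-=\deg\det N_\lambda+2w_0.$$

The moment map is smooth at $p$. So the derived fiber of $\operatorname{gr}M$ at $p$ has cohomology $H^*(\mathcal F(M)|_\lambda)\otimes\wedge^\bullet\mathfrak{gl}_n$. The second factor has extreme weights $\pm w_0$. Removing it shrinks the interval of Proposition 4.1 by $w_0$ at each end, which leaves $[m_\lambda^-,m_\lambda^+]$. ∎

**Corollary 4.3.** *For $c\ge0$, restriction gives an isomorphism $(\operatorname{gr}M)^G\cong H^0(Y,\mathcal F(M))$.*

*Proof.* The Kempf–Ness strata of $T^*X$ are indexed by the codimension $k\ge1$ of $\mathbb C\langle x,y\rangle\mathsf v$. The corresponding cocharacter has weight $0$ on this subspace and weight $-1$ on a complement. The determinant of the conormal bundle of the stratum has weight $k(n-k)+k$, and $w_-=k(n-k)$.

By Proposition 4.1, the $G$-weights of $\operatorname{gr}M$ at the center of the stratum are at most $k(n-k)-ck$. This is less than $k(n-k)+k$. So the quantization theorem [Tel00], [HL15, Theorem 3.29] applies. ∎

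**Proposition 4.4.** *Let $c\ge0$, and suppose that $\mathcal F(M)$ is acyclic. Then $\mathbb H(M)$ has a good filtration, functorial in $M$, such that*
$$\operatorname{gr}\mathbb H(M)\cong\Phi(\mathcal F(M)),\qquad F_p\,\mathrm e\mathbb H(M)=(F_pM)^G.$$

*Proof.* By acyclicity, $\operatorname{Hom}(\mathscr P,\mathscr M)$ is $\hbar$-flat with reduction $\Phi(\mathcal F(M))$. Its $A$-finite part $\mathbf N$ is therefore the Rees module of an $H_c$-module $N$ with a good filtration.

The natural map from the Rees module of $M^G$ to $\mathrm e\mathbf N$ is an isomorphism modulo $\hbar$, by Corollary 4.3. It is an isomorphism by flatness and the graded Nakayama lemma. Morita equivalence gives $N=\mathbb H(M)$. ∎

## 5. Vanishing of higher cohomology

### 5.1. Slope zero

Put $P_\lambda=\Phi^{-1}(\mathbb C[y]\otimes V_\lambda)$. Explicitly, it is the Koszul complex $(\mathcal P\otimes\wedge^\bullet\mathfrak h^*\otimes V_\lambda)^{S_n}$.

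**Lemma 5.1.** *The objects $q^{-\ell/2}P_\lambda$ satisfy the hypotheses of Lemma 3.4 for $s=0$. Hence every sheaf in $\mathcal W_0$ is acyclic.*

*Proof.* The complex $P_\lambda$ is supported on $\mathcal L$. The polynomial $\widetilde H_\mu$ has $q$-degree $n(\mu')$ and $t$-degree $n(\mu)$, and $\wedge^\bullet\mathfrak h^*$ has degrees in $[0,\ell]$. So $P_\lambda|_\mu$ has degrees in $[-n(\mu),n(\mu')+\ell]$.

The degree $-n(\mu)$ occurs only through $\wedge^0\mathfrak h^*$ and the coefficient of $q^0t^{n(\mu)}$ in $\widetilde H_\mu$. By the Hall–Littlewood specialization, this coefficient is the Schur function of $\mu$. ∎

**Lemma 5.2.** *Let $c\ge0$, and suppose that $E=\mathcal F(M_c(\lambda))$ is acyclic. Then $\lambda$ is the only leading partition of $E$, and $\operatorname{bot}_\lambda E$ is a line in cohomological degree $0$.*

*Proof.* The class of $L_c(\lambda)$ is $[\Delta_c(\lambda)]$ plus a combination of $[\Delta_c(\mu)]$ with $\kappa(\mu)<\kappa(\lambda)$. The K-class of a graded $\mathbb C[x,y]\rtimes S_n$-module supported on $x=0$ is determined by its character. By Proposition 4.4, after setting $\hbar=1$, the class $[E]$ is therefore $q^{c\kappa(\lambda)-\ell/2}[P_\lambda]$ plus a combination of such $[P_\mu]$.

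Apply Lemmas 5.1 and 3.3(3) at $\hbar=1$. The class $[E|_\nu]$ vanishes when $\nu\neq\lambda$ and $\kappa(\nu)\ge\kappa(\lambda)$. The class $[E|_\lambda]$ is a monomial times $\Lambda(N_\lambda)$.

On the other hand, let $\nu$ be leading for $E$. By Lemma 3.3(2) and (3), $\operatorname{bot}_\nu E$ is a nonzero vector space in cohomological degree $0$. Thus $[E|_\nu]$ is $\dim\operatorname{bot}_\nu E$ times a monomial times $\Lambda(N_\nu)$. Comparing the two descriptions proves the lemma. ∎

Whenever the lemma applies, we shift the Hodge filtration of $M_c(\lambda)$ so that
$$\operatorname{bot}_\lambda\mathcal F(M_c(\lambda))=q^{c\kappa(\lambda)-\ell/2}\,t^{n(\lambda)}.\tag{5.1}$$

### 5.2. Induction over the walls

**Theorem 5.3.** *Let $s\geq0$ be rational.*

1. *Every coherent sheaf in $\mathcal W_s$ is acyclic.*
2. *If $s$ is not a wall, then $S^s_\lambda:=q^{\ell/2-s\kappa(\lambda)}\mathcal F(M_s(\lambda))$ depends only on the alcove of $s$, and its class is $\mathrm{Stab}^s_\lambda$.*
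3. *For rational $c>0$, the sheaves $\mathcal S^\pm_\lambda:=q^{c\kappa(\lambda)-\ell/2}S^{c\pm\varepsilon}_\lambda$ lie in $\mathcal W_c$. For $\mu\neq\lambda$, they satisfy $\operatorname{bot}_\mu\mathcal S^-_\lambda=0$ and $\operatorname{top}_\mu\mathcal S^+_\lambda=0$.*

*Proof.* Lemma 5.1 gives (1) at the wall $0$. Let $w<w'$ be consecutive walls, and assume (1) at $w\ge0$. Fix a rational $s\in(w,w')$, and put $E=\mathcal F(M_s(\lambda))$.

The sheaf $E$ lies in $\mathcal W_s$ by Corollary 4.2, and it is nonzero by Corollary 4.3. Its degrees lie in one coset of $\mathbb Z$. If $\nu$ is leading for $E$, this coset contains $m^-_\nu$, by Lemma 3.3(3). So $S=q^{\ell/2-s\kappa(\nu)}E$ has integer degrees, and those of $S|_\mu$ lie in
$$s(\kappa(\mu)-\kappa(\nu))+[-n(\mu),\,n(\mu')+\ell].\tag{5.2}$$

As $s$ moves in the alcove, the endpoints of (5.2) are either constant or never integers. Hence (5.2) remains true for the same sheaf $S$ when $s$ is replaced by any $s'\in[w,w']$.

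Taking $s'=w$ shows that a twist of $E$ lies in $\mathcal W_w$. So $E$ is acyclic. By Lemma 5.2, $\nu=\lambda$, and every other $I_\mu$ in the support has $\kappa(\mu)<\kappa(\lambda)$. Together with (5.1) and Lemma 3.3(3), this gives $[S]=\mathrm{Stab}^s_\lambda$.

For these $\mu$, the endpoints of (5.2) decrease strictly with $s'$, and they are not integers for $s'\in(w,w')$. So the lower endpoint is not attained for $s'\in(w,w']$, and the upper endpoint is not attained for $s'\in[w,w')$.

For $s'\in(w,w']$, the acyclic sheaves $q^{s'\kappa(\lambda)-\ell/2}S^s_\lambda$ therefore satisfy the hypotheses of Lemma 3.4. That lemma gives (1) on $(w,w']$ and shows that $S^s_\lambda$ is independent of $s$. This completes the induction. Part (3) restates the assertion about endpoints. ∎

**Theorem 5.4.** *Let $c\ge0$ be rational and $M\in\mathrm{MHM}_c$. Then $\mathcal F(M)$ is acyclic, and*
$$H^0(Y,\mathcal F(M)\otimes\mathcal P^\vee)\cong\operatorname{gr}\mathbb H(M)$$
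*as bigraded $\mathbb C[x,y]\rtimes S_n$-modules. The functor $M\mapsto\operatorname{gr}\mathbb H(M)$ is exact.*

*Proof.* Combine Corollary 4.2, Theorem 5.3(1) and Proposition 4.4. Exactness follows from (H1) and acyclicity. ∎

**Corollary 5.5.** *Conjecture 1.1 of [Ma] holds for every $m>0$ coprime to $n$. For every generic $s>0$, the series $\mathbf s^s_\lambda$ is Schur positive.*

*Proof.* Up to a grading shift, the sheaf $\mathcal F_{m/n}$ of [Ma] is $\mathcal F(M)$, where $M$ is the cuspidal module tensored with $\mathcal O_V$. It is acyclic by Theorem 5.4. Acyclicity is the only hypothesis of [Ma, Theorem 7.5], which identifies the sections with the associated graded for the filtration used there.

Finally, $\mathbf s^s_\lambda$ is the character of the module $\Phi(S^s_\lambda)$. ∎

*Remark 5.6.* Step 1 of Proposition 4.1 applies directly to parabolic inductions of cuspidal modules, since cuspidal modules are clean. These are the modules used in [BHM26]. One of $x,y$ is nilpotent on their singular support, and the weight conditions are preserved by exchanging $x$ and $y$. So their sheaves are acyclic as well.

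## 6. Standard and costandard modules

Fix a rational $c>0$. If $s$ is not a wall, then $L_s(\lambda)=\Delta_s(\lambda)$. Hence, at $\hbar=1$, each $\Phi(\mathcal S^\pm_\lambda)$ has the character of $\Delta_c(\lambda)$.

Lemma 3.3 and Theorem 5.3(3) give, for either sign,
$$R\operatorname{Hom}(\mathcal S^\pm_\mu,\mathcal S^\pm_\nu)_0=\delta_{\mu\nu}\,\mathbb C\qquad\text{if }\kappa(\mu)=\kappa(\nu).\tag{6.1}$$

### 6.1. Moving Hodge modules to a wall

The next lemma is a normal crossing instance of the semicontinuity in [DV].

**Lemma 6.1.** *For each $\lambda$ and each sign, there is $\widetilde M\in\mathrm{MHM}_c$ such that $\mathcal F(\widetilde M)$ is a direct sum of sheaves $\hbar^k\mathcal S^\pm_\nu$ with $\kappa(\nu)=\kappa(\lambda)$, and $\nu=\lambda$ occurs.*

*Proof.* Choose a rational $s$ on the given side of $c$, close to $c$ and with large denominator. The choice can be made uniformly, because there are finitely many orbits.

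Write $M_s(\lambda)=\mathrm{IC}(O,\mathcal K)$. The character $s\operatorname{tr}$ integrates to the stabilizer of a point of $O$. Since the denominator is large, $\det$ is trivial on this stabilizer. So $\mathcal K=\mathcal O_Of^s$, where $f$ is an invertible function on $O$ of weight $\det^{-1}$. It is homogeneous along $\mathfrak g$, say of degree $m$.

Take $\pi:Z\to\overline O$ as in Step 2 of Proposition 4.1, and write $\operatorname{div}f=\sum m_iD_i$. Put $\mathcal E=\mathcal O_Z(\sum\lfloor sm_i\rfloor D_i)$. For $s'\in\{s,c\}$, the logarithmic connection $\mathcal Ef^{s'}$ has residues
$$\beta_i(s')=s'm_i-\lfloor sm_i\rfloor.$$
They lie in $[0,1]$, because $s$ is close to $c$. Define
$$\mathcal M_{s'}=\mathscr D_Z\otimes_{\mathscr D_Z(\log D)}\mathcal E(D)f^{s'},$$
with its order filtration.

Locally, this is an exterior product of structure sheaves and the modules in (H3). Thus $\mathcal M_s=j_*\mathcal K$. Likewise $\mathcal M_c$ is a mixed Hodge module: it extends $f^c$ by $!$ across the $D_i$ with $\beta_i(c)=1$, and by $*$ across the others.

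Both modules have associated graded
$$\operatorname{Sym}T_Z\otimes_{\operatorname{Sym}T_Z(-\log D)}\mathcal E(D),$$
with the same $G$-action. Their Euler gradings differ by $(c-s)m$. Put $\widetilde M=H^0\pi_+\mathcal M_c$ and $\widetilde M_s=H^0\pi_+\mathcal M_s$. By (H2),
$$\mathcal F(\widetilde M)\cong q^{(c-s)m}\mathcal F(\widetilde M_s).$$

The module $\widetilde M_s$ contains $M_s(\lambda)$, and its $H_{\mathfrak g}$-eigenvalues lie in $sm-\frac\ell2+\mathbb Z$. If $M_s(\nu)$ is a composition factor, then $s(\kappa(\nu)-m)\in\mathbb Z$. The large denominator forces $\kappa(\nu)=m$. Factors killed by $\mathbb H$ are killed by $\mathcal F$, by Theorem 5.4.

Therefore $\mathcal F(\widetilde M)$ is an iterated extension of sheaves $\hbar^k\mathcal S^\pm_\nu$ with $\kappa(\nu)=m=\kappa(\lambda)$. The extensions split by (6.1). ∎

### 6.2. Hodge lifts of standard modules

**Theorem 6.2.** *There are $M^\pm_\lambda\in\mathrm{MHM}_c$ with*
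$$\mathbb H(M^-_\lambda)\cong\Delta_c(\lambda),\qquad\mathbb H(M_\lambda^+)\cong\nabla_c(\lambda),\qquad\mathcal F(M^\pm_\lambda)\cong\mathcal S^\pm_\lambda.$$
*In particular, (1.1) holds.*

*Proof.* Take $\widetilde M$ from Lemma 6.1 for the minus sign. By characters, $\mathbb H(\widetilde M)$ has $L_c(\lambda)$ as a composition factor, and all its factors $L_c(\nu)$ have $\kappa(\nu)\le\kappa(\lambda)$. Let $M\subset\widetilde M$ be a Hodge submodule that is minimal among those having $M_c(\lambda)$ as a composition factor.

For a simple $L\in\mathcal C_c$, the surjection $M\to\operatorname{Hom}_{\mathscr D}(M,L)^*\otimes L$ is a morphism of Hodge modules, by (H4). Every nonzero complex mixed Hodge structure has a one-dimensional quotient. So minimality implies that $\operatorname{Hom}_{\mathscr D}(M,L)=0$ for $L\neq M_c(\lambda)$, and that this space is a line for $L=M_c(\lambda)$.

Thus the $\mathscr D$-module $M$ has simple top $M_c(\lambda)$. Since $\mathbb H$ is a quotient functor, $\mathbb H(M)$ has simple top $L_c(\lambda)$. It has no $\mathrm h$-weights above those of $L_c(\lambda)$, so it is a quotient of $\Delta_c(\lambda)$.

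The partition $\lambda$ is leading for $\mathcal F(M)$. By Lemma 3.3, there is a nonzero map $\hbar^k\mathcal S^-_\lambda\to\mathcal F(M)$ for some $k$. Its composite with the inclusion into $\mathcal F(\widetilde M)$ is nonzero, hence split injective by (6.1).

So $\hbar^k\Phi(\mathcal S^-_\lambda)$ is a direct summand of $\operatorname{gr}\mathbb H(M)$. This summand already has the character of $\Delta_c(\lambda)$. Therefore $\mathbb H(M)=\Delta_c(\lambda)$ and $\mathcal F(M)=\hbar^k\mathcal S^-_\lambda$. Shift the filtration to remove $\hbar^k$.

For the plus sign, take a minimal quotient $M$ of $\widetilde M$ having $M_c(\lambda)$ as a factor. The dual argument shows that $M$ has simple socle, so $\mathbb H(M)\subset\nabla_c(\lambda)$. Lemma 3.3 gives a nonzero map $\mathcal F(M)\to\hbar^k\mathcal S^+_\lambda$, which is split surjective by (6.1). Comparing characters finishes the proof. ∎

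Take composition series of $M^\pm_\mu$ in $\mathrm{MHM}_c$. They give polynomials $\mathsf D^\pm_{\mu\lambda}\in\mathbb N[\hbar^{\pm1}]$ with
$$[\mathcal S^\pm_\mu]=\sum_\lambda\mathsf D^\pm_{\mu\lambda}\,[\mathcal F(M_c(\lambda))].\tag{6.2}$$
At $\hbar=1$ these are the decomposition numbers of $\mathcal O_c$. By (5.1), $\mathsf D^\pm_{\mu\mu}=1$. It remains to find the other powers of $\hbar$.

## 7. Simple modules

### 7.1. Rigidity of gradings

Let $R=\mathbb C[[u]]$. Category $\mathcal O$ for $H_{c+u}$ is the category of finitely generated modules over a basic $R$-algebra $\mathsf E$, free of finite rank [GGOR03, Rou08]. Let $1_\lambda$ be its primitive idempotents and $J$ its radical.

**Lemma 7.1.** *Every $R$-linear derivation of $\mathsf E$ is inner.*

*Proof.* Let $\mathcal H$ be the Hecke algebra of $S_n$ over $R$ with parameter $e^{2\pi i(c+u)}$. It is a symmetric $R$-algebra, so its Hochschild cochain complex is the $R$-dual of its Hochschild chain complex. This gives an exact sequence
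$$0\to\operatorname{Ext}^1_R(HH_0(\mathcal H),R)\to HH^1(\mathcal H)\to\operatorname{Hom}_R(HH_1(\mathcal H),R)\to0.$$
Over $\mathbb C((u))$ the algebra is split semisimple, so $HH_1$ is torsion. The cocenter $HH_0$ is spanned by one element for each conjugacy class [GP93], and this number is its generic rank. So $HH_0$ is free, and $HH^1(\mathcal H)=0$.

The KZ functor is a quotient functor that is fully faithful on projectives [GGOR03], [Rou08, Theorem 5.3]. So there is an idempotent $\phi\in\mathsf E$ such that $\phi\mathsf E\phi$ is Morita equivalent to $\mathcal H$ and $\mathsf E=\operatorname{End}_{\phi\mathsf E\phi}(\phi\mathsf E)^{\rm op}$.

Let $\partial$ be a derivation. Subtracting inner derivations, we may assume first that $\partial\phi=0$, and then that $\partial$ vanishes on $\phi\mathsf E\phi$. On $\phi\mathsf E$ it is then right multiplication by some $a\in\mathsf E$. For $z\in\phi\mathsf E$ and $h\in\mathsf E$,
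$$z\,\partial h=\partial(zh)-(\partial z)h=z(ha-ah).$$
Since $\phi\mathsf E$ is faithful, $\partial h=ha-ah$. ∎

By a **grading** on $\mathsf E$ we mean compatible $\mathbb Z$-gradings on the quotients $\mathsf E/J^k$, with each $1_\lambda$ in degree $0$ and $u$ in degree $2$.

The module $\Delta_c(\mu)$ is the quotient of $\mathsf E1_\mu$ by $u$ and by the submodule generated by the components $1_\nu$ with $\kappa(\nu)>\kappa(\mu)$. The module $\nabla_c(\mu)$ is dual to the analogous right module. So a grading on $\mathsf E$ grades both, with the $1_\mu$-component in degree $0$. Their **graded decomposition numbers** are the graded dimensions, in a variable $v$, of the $1_\lambda$-components.

**Lemma 7.2.** *For any two gradings on $\mathsf E$, there are integers $k_\lambda$ such that the graded decomposition numbers indexed by $(\mu,\lambda)$ differ by the factor $v^{k_\lambda-k_\mu}$. The same integers work for standard and for costandard modules.*

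*Proof.* Let $\partial_1,\partial_2$ be the two grading derivations. Their difference is continuous and kills $u$, so it is $R$-linear. By Lemma 7.1 it equals $\operatorname{ad}a$. Write $a=\sum k_\lambda1_\lambda+a'$ with $k_\lambda\in\mathbb C$ and $a'\in J$.

On $1_\lambda(J^j/J^{j+1})1_\mu$ we have $\partial_1=\partial_2+k_\lambda-k_\mu$. The radical layers of the left and right standard modules are quotients of these spaces, which proves the claim about decomposition numbers. The differences $k_\lambda-k_\mu$ are integers within a block, and we may add a constant on each block. ∎

We use the level one case of Webster's theorem [Web17, Theorems A–C, Theorem 3.9 and §4]. It identifies the deformed category $\mathcal O$ with modules over the completion of a graded cellular weighted KLR algebra over $\mathbb C[u]$, and it computes the graded decomposition numbers. In our notation it reads as follows.

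**Theorem 7.3** (Webster). *For $b\ge2$, the algebra $\mathsf E$ has a grading for which the graded decomposition numbers of $\Delta_c(\mu)$ and $\nabla_c(\mu)$ are $d_{\mu\lambda}(v)$ and $d_{\mu\lambda}(v^{-1})$.*

Any two labeled systems of primitive idempotents are conjugate, so the choice of the $1_\lambda$ does not matter.

### 7.2. The Hodge grading

**Proposition 7.4.** *The algebra $\mathsf E$ has a grading whose graded decomposition numbers are $\mathsf D^-_{\mu\lambda}$ and $\mathsf D^+_{\mu\lambda}$, with $\hbar=v^2$.*

*Proof.* Let $\widehat{\mathcal C}$ be the Serre subcategory of holonomic $\mathscr D$-modules generated by the simple objects of $\mathcal C_c$. On its objects, $\tau(\mathfrak{gl}_n)$ acts locally finitely. Let $u$ be the nilpotent part of $-\tau(\mathrm{id}_V)/n$. The actions of $\tau(\mathfrak g)$ and of the semisimple part of $\tau^c(\mathrm{id}_V)$ integrate to $G$.

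Use (2.1) with parameter $c+u$. The argument of Section 2.3 extends $\mathbb H$ to an $R$-linear quotient functor from $\widehat{\mathcal C}$ onto finite-dimensional $\mathsf E$-modules.

Fix a Hodge structure on each simple $L\in\widehat{\mathcal C}$, normalized by (5.1) when $L=M_c(\lambda)$. Put $Q_1(L)=L$. Define $Q_{k+1}(L)$ as the universal extension
$$0\to\bigoplus_{L'}\operatorname{Ext}^1_{\mathscr D}(Q_k(L),L')^*\otimes L'\to Q_{k+1}(L)\to Q_k(L)\to0.$$
Its class is an identity map, hence a morphism of Hodge structures. By (H4), the sequence lifts to mixed Hodge modules.

The $Q_k(L)$ are the quotients of the pro-projective cover of $L$ by the powers of its radical. Therefore
$$\mathsf B=\varprojlim\operatorname{End}_{\mathscr D}\Bigl(\bigoplus_LQ_k(L)\Bigr)^{\rm op}$$
is a pro-algebra in mixed Hodge structures, and $\widehat{\mathcal C}$ is its category of finite-dimensional modules. The algebra $\mathsf E$ is the corner of $\mathsf B$ at the simple objects $M_c(\lambda)$.

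Deligne's bigrading $I^{p,p'}$ is functorial and compatible with tensor products, so it bigrades $\mathsf E$. Give $I^{p,p'}$ the degree $-2p$.

The element $u$ is a multiple of the logarithm of the unipotent monodromy for the scaling of $V$. On a monodromic mixed Hodge module, this logarithm is a morphism $M\to M(-1)$; see [CD23] and [DV, §2.2]. So $u$ has type $(-1,-1)$ and degree $2$. We have obtained a grading on $\mathsf E$.

For $M\in\mathrm{MHM}_c$ and large $k$, the Hodge structures $\operatorname{Hom}_{\mathscr D}(Q_k(M_c(\lambda)),M)$ make $\mathbb H(M)$ a graded $\mathsf E$-module, exactly in $M$. A composition factor $M_c(\lambda)\otimes\mathbb C^{p,p'}$ contributes a line of degree $-2p$ to the $1_\lambda$-component. It contributes $\hbar^{-p}[\mathcal F(M_c(\lambda))]$ to $[\mathcal F(M)]$.

Apply this to $M^\pm_\mu$. The $1_\mu$-component has degree $0$. It generates $\Delta_c(\mu)$ and cogenerates $\nabla_c(\mu)$. So these gradings are the ones defined in Section 7.1, and their graded decomposition numbers are the coefficients in (6.2). ∎

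### 7.3. Bigraded characters

**Theorem 7.5.** *There are integers $k_\lambda$ such that*
$$\mathsf D^-_{\mu\lambda}=v^{k_\lambda-k_\mu}d_{\mu\lambda}(v),\qquad\mathsf D^+_{\mu\lambda}=v^{k_\lambda-k_\mu}d_{\mu\lambda}(v^{-1}).$$
*Consequently (1.2) holds.*

*Proof.* If $b=1$, then $\mathcal O_c$ is semisimple and both matrices are the identity. Otherwise, apply Lemma 7.2 to the gradings of Proposition 7.4 and Theorem 7.3.

To obtain (1.2), invert (6.2), apply $\operatorname{ch}\Phi$, and use Theorem 5.4. ∎

Define the wall-crossing matrix $\mathsf R$ by $[\mathcal S^-_\mu]=\sum_\nu\mathsf R_{\mu\nu}[\mathcal S^+_\nu]$. It is unitriangular and depends only on the stable bases of slopes $c\pm\varepsilon$.

**Corollary 7.6.** *The matrix $\mathsf R$ is conjugate, by $\operatorname{diag}(v^{k_\lambda})$, to the matrix $d(v)\,d(v^{-1})^{-1}$ of the Leclerc–Thibon involution. Moreover, for $\mu\neq\lambda$, the polynomials $\mathsf D^-_{\mu\lambda}$ and $-\mathsf D^+_{\mu\lambda}$ are the sums of the positive and of the negative terms, respectively, of*
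$$\sum_{\kappa(\nu)<\kappa(\mu)}\mathsf R_{\mu\nu}\,\mathsf D^+_{\nu\lambda}.$$
*This determines all coefficients of (1.2) by induction on $\kappa(\mu)$.*

*Proof.* The classes $[\mathcal F(M_c(\lambda))]$ are linearly independent, by Lemma 5.2. So (6.2) gives $\mathsf D^-=\mathsf R\,\mathsf D^+$, and the first claim follows from Theorem 7.5.

The displayed sum equals $\mathsf D^-_{\mu\lambda}-\mathsf D^+_{\mu\lambda}$. Since $d_{\mu\lambda}\in v\mathbb N[v]$ for $\mu\ne\lambda$, these two polynomials have no monomial in common. ∎

*Example 7.7.* Let $n=2$ and $c=3/2$. Then $Y=T^*\mathbb P^1$, and $\mathcal L$ is the union of the zero section and one fiber. We have $\mathcal S^-_{(2)}=\mathcal O_{\mathcal L}(1)$ and $\mathcal S^+_{(2)}=q^{-1}\mathcal O_{\mathcal L}(2)$. The simple modules have characters
$$\operatorname{ch}\operatorname{gr}L_c(2)=(q+t)s_2+s_{11},\qquad \operatorname{ch}\operatorname{gr}L_c(1,1)=q^{-2}\,\frac{s_{11}+t\,s_2}{1-t^2}.$$
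The off-diagonal entries of $\mathsf D^-$ and $\mathsf D^+$ are $\hbar^2$ and $\hbar$. This agrees with $d_{(2),(1,1)}=v$ and $k_{(1,1)}-k_{(2)}=3$.

## References

[AH08] P. Achar and A. Henderson, *Orbit closures in the enhanced nilpotent cone*, Adv. Math. 219 (2008).

[BE09] R. Bezrukavnikov and P. Etingof, *Parabolic induction and restriction functors for rational Cherednik algebras*, Selecta Math. 14 (2009).

[BF14] R. Bezrukavnikov and M. Finkelberg, *Wreath Macdonald polynomials and the categorical McKay correspondence*, Camb. J. Math. 2 (2014).

[BGS96] A. Beilinson, V. Ginzburg and W. Soergel, *Koszul duality patterns in representation theory*, J. Amer. Math. Soc. 9 (1996).

[BHM26] P. Boixeda Alvarez, T. Hameister and X. Ma, *Affine Springer fibers, Cherednik algebra modules and Hilbert schemes: torus link case*, arXiv:2611.14190.

[BKR01] T. Bridgeland, A. King and M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).

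[BLM26] R. Bezrukavnikov, I. Losev and X. Ma, *On the elliptic Hall category*, arXiv:2610.33992.

[CD23] Q. Chen and B. Dirks, *On V-filtration, Hodge filtration and Fourier transform*, Selecta Math. 29 (2023).

[DV] D. Davis and K. Vilonen, *Unitary representations of real groups and localization theory for Hodge modules*, arXiv:2309.13215.

[FRW21] L. Fehér, R. Rimányi and A. Weber, *Motivic Chern classes and K-theoretic stable envelopes*, Proc. Lond. Math. Soc. 122 (2021).

[GG06] W. L. Gan and V. Ginzburg, *Almost-commuting variety, D-modules, and Cherednik algebras*, Int. Math. Res. Pap. (2006).

[GGOR03] V. Ginzburg, N. Guay, E. Opdam and R. Rouquier, *On the category O for rational Cherednik algebras*, Invent. Math. 154 (2003).

[GGS09] V. Ginzburg, I. Gordon and J. T. Stafford, *Differential operators and Cherednik algebras*, Selecta Math. 14 (2009).

[GN17] E. Gorsky and A. Neguț, *Infinitesimal change of stable basis*, Selecta Math. 23 (2017), arXiv:1510.07964.

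[GP93] M. Geck and G. Pfeiffer, *On the irreducible characters of Hecke algebras*, Adv. Math. 102 (1993).

[Hai01] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001).

[Hai02] M. Haiman, *Vanishing theorems and character formulas for the Hilbert scheme of points in the plane*, Invent. Math. 149 (2002).

[HL15] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).

[KR08] M. Kashiwara and R. Rouquier, *Microlocalization of rational Cherednik algebras*, Duke Math. J. 144 (2008).

[KS23] Y. Kononov and A. Smirnov, *Pursuing quantum difference equations II: 3D-mirror symmetry*, Int. Math. Res. Not. (2023), arXiv:2008.06309.

[KW22] J. Koncki and A. Weber, *Twisted motivic Chern class and stable envelopes*, Adv. Math. 404 (2022).

[Lau83] G. Laumon, *Sur la catégorie dérivée des D-modules filtrés*, Lecture Notes in Math. 1016, Springer, 1983.

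[Los12] I. Losev, *Isomorphisms of quantizations via quantization of resolutions*, Adv. Math. 231 (2012).

[Los14] I. Losev, *On Procesi bundles*, Math. Ann. 359 (2014).

[LT96] B. Leclerc and J.-Y. Thibon, *Canonical bases of q-deformed Fock spaces*, Int. Math. Res. Not. (1996).

[Ma] X. Ma, *From Cherednik algebras to torus knot homology via cuspidal D-modules*, arXiv:2407.00971.

[Oko17] A. Okounkov, *Lectures on K-theoretic computations in enumerative geometry*, IAS/Park City Math. Ser. 24 (2017).

[Rou08] R. Rouquier, *q-Schur algebras and complex reflection groups*, Mosc. Math. J. 8 (2008).

[Sai88] M. Saito, *Modules de Hodge polarisables*, Publ. Res. Inst. Math. Sci. 24 (1988).

[Sai90] M. Saito, *Mixed Hodge modules*, Publ. Res. Inst. Math. Sci. 26 (1990).

[SS] C. Sabbah and C. Schnell, *The MHM project*, online book.

[Tel00] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).

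[Web17] B. Webster, *Rouquier's conjecture and diagrammatic algebra*, Forum Math. Sigma 5 (2017), arXiv:1306.0074.
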